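\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}

\title{Topologically slice links in simply connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
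For every closed, simply connected 4-manifold $X$, we determine the least number of components of a link that is not topologically slice in $X$. It is $b_2(X)$ if the intersection form is odd, and $b_2(X)/2+1$ if it is even. In particular, some 2-component link is not topologically slice in $\CP\#\bCP$, which answers a question of Marengon and McDonald. The main new tool is a bound on Casson-Gordon signatures that does not depend on the torsion in the homology of a filling. As further consequences, the topological non-orientable 4-genus of knots is unbounded, and the linking form does not determine the topological rational homology cobordism class of a rational homology 3-sphere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

One way to probe a closed 4-manifold $X$ is to ask which knots and links bound discs in the punctured manifold $X^\circ := X\setminus \operatorname{Int}B^4$. We call a link $L\subset S^3=\del X^\circ$ \emph{topologically slice in $X$} if its components bound pairwise disjoint, locally flat discs in $X^\circ$, and \emph{smoothly slice in $X$} if $X$ and the discs are smooth.

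Knots alone often give no information: by Norman \cite{Nor} and Suzuki \cite{Suz}, all of them are smoothly slice in $S^2\times S^2$ and in $\CP\#\bCP$. Two components suffice to obstruct topological sliceness in $S^2\times S^2$, by Miyazaki-Yasuhara \cite{MY} (see \cite{MM26} for other examples in the smooth category). For $\CP\#\bCP$, Marengon and McDonald found a 2-component link that is not smoothly slice and a 3-component link that is not topologically slice \cite[Theorems 1.1 and 7.1]{MM24}. They asked whether two components suffice in the topological category. Our first result says that they do.

\begin{theorem}\label{thm:example}
Let $T_{2,-3}$ be the left-handed trefoil. The split union of $\#^6T_{2,-3}$ and $\#^7T_{2,-3}$ is not topologically slice in $\CP\#\bCP$.
\end{theorem}

A new example is needed here, because the 2-component link of \cite{MM24} is topologically slice in $\CP\#\bCP$ (Remark \ref{rem:MM}).

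Our main result solves the same problem in all closed, simply connected 4-manifolds. Write $s(X)$ for the least number of components of a link that is not topologically slice in $X$, and $Q_X$ for the intersection form.

\begin{theorem}\label{thm:main}
If $X$ is a closed, simply connected, topological 4-manifold, then
\[
s(X)=\begin{cases} b_2(X) & \text{if $Q_X$ is odd,}\\[2pt] \tfrac12 b_2(X)+1 & \text{if $Q_X$ is even.}\end{cases}
\]
\end{theorem}

The earlier general upper bounds were $b_2(X)+2$, due to Yasuhara \cite{Yas}, and $b_2(X)+1$ for even forms \cite[Proposition 3.2]{MM24}. The manifolds with $s(X)=1$ were determined by Kasprowski-Powell-Ray-Teichner \cite[Corollary 1.15]{KPRT}; see also \cite{COP}.

Every $n$-component link is smoothly slice in $\#^n(S^2\times S^2)$ by \cite[Proposition 1.3]{MM24}. Theorem \ref{thm:main} shows that this is optimal.

\begin{corollary}\label{cor:smooth}
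In both the smooth and the topological category, the least number of components of a link that is not slice in $\#^n(S^2\times S^2)$ is $n+1$.
\end{corollary}

The lower bound in Theorem \ref{thm:main} comes from Freedman's classification and a lemma on unimodular lattices. For the upper bound, we construct links whose slice discs cannot satisfy any homological relation.

\begin{theorem}\label{thm:independent}
For every $N\geq0$ there are knots $K_0$ and $K_1$, with $\Arf K_0=0$ and $\Arf K_1=1$, that have the following property. Let $X$ be a closed, connected, oriented, topological 4-manifold, and let $p$ be a prime with $\dim H_2(X;\F_p)\leq N$. If a split union of copies of $K_0$ and $K_1$ bounds disjoint locally flat discs in $X^\circ$, then the classes of these discs are linearly independent in $H_2(X;\F_p)$.
\end{theorem}

The strategy is to turn a relation modulo $p$ into a $p$-fold branched cover $V$ with small second Betti number, and to obstruct $V$ with Casson-Gordon signatures. The difficulty is that the usual estimates for these signatures involve the mod $q$ Betti numbers of $V$ for a second prime $q$, over which we have no control. For orientable surfaces in $B^4$ one gets around this with the infinite cyclic cover of the exterior \cite{CG, Gil82}, but in our setting there need not be one. We show that the dependence on mod $q$ Betti numbers disappears if the character is extended from $\del V$ to $V$ in a suitable way (Theorem \ref{thm:bound}). This has two applications outside our main topic.

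\begin{corollary}\label{cor:nonorientable}
For every $N$ there is a knot that bounds no connected, locally flat surface $F\subset B^4$, orientable or not, with $b_1(F)\leq N$.
\end{corollary}

\begin{corollary}\label{cor:Witt}
If $\sigma_K(-1)\notin\{0,-2\}$, then $S^3_4(K)$ bounds no topological rational homology ball, although its linking form is metabolic.
\end{corollary}

Corollary \ref{cor:nonorientable} was proved for ribbon surfaces by Gilmer-Livingston \cite{GL} and for smooth surfaces by Batson \cite{Bat}; to our knowledge the locally flat case was open. Corollary \ref{cor:Witt} disproves the conjecture that the linking form gives an isomorphism from the topological rational homology cobordism group to the Witt group $W(\Q/\Z)$; see \cite{KL} and \cite[Section A.4]{Cha21}.

\begin{remark}
For a general smooth $X$ our results give only an upper bound for the smooth analogue of $s(X)$, since the discs that we construct are merely locally flat. For instance, $s(K3)=12$, whereas it is unknown whether all knots are smoothly slice in $K3$ \cite[Section 7]{Man}.
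\end{remark}

\section{Review of some topological obstructions}

Unless stated otherwise, manifolds are compact, oriented and topological, embeddings are locally flat, and homology has integer coefficients. We use the foundational results on topological 4-manifolds from \cite{FQ}, such as the annulus theorem and the existence of normal bundles, without further comment.

A slice disc has a class in $H_2(X^\circ,S^3)\cong H_2(X)$. If knots $A$ and $B$ bound disjoint discs with classes $\alpha$ and $\beta$, then $\alpha\cdot\beta=-\lk(A,B)$.

\subsection{Levine-Tristram signatures}
We write $\sigma_K\colon S^1\to\Z$ for the signature function of a knot $K$. Let $u\colon\Q/\Z\to\{0,1\}$ be the indicator function of the interval $(\frac16,\frac56)$. For $s\neq\pm\frac16$, the trefoils have
\[
\sigma_{T_{2,\pm3}}(e^{2\pi is})=\mp2u(s).
\]
In the subgroup of $\Q/\Z$ of order $m$, the function $u$ has $2\lfloor m/6\rfloor+1$ zeros. Hence
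\begin{equation}\label{eq:half}
\frac1m\sum_{j=0}^{m-1}u(j/m)>\frac12\qquad\text{for every prime power $m>2$.}
\end{equation}

\subsection{Casson-Gordon signatures}
A \emph{character} is a homomorphism to $\CC^*$ with finite image. A character $\chi$ of the first homology of a 4-manifold $V$ defines twisted homology groups $H_*(V;\CC_\chi)$ and a twisted signature $\sigma_\chi(V)$.

Let $Y$ be a closed 3-manifold, possibly disconnected, and let $\chi$ be a character of $H_1(Y)$. For some $r>0$, the union of $r$ copies of $Y$ bounds a 4-manifold $V$ over which $\chi$ extends to a character. Set
\[
\sigma(Y,\chi):=\tfrac1r\bigl(\sigma_\chi(V)-\sigma(V)\bigr).
\]
This is the invariant of \cite{CG}, with the opposite sign. Twisted and ordinary signatures agree on closed topological 4-manifolds (see \cite[Section 14B]{Wall}). Therefore $\sigma(Y,\chi)$ depends neither on $V$ nor on the extension of $\chi$, whose order may be larger than that of $\chi$. It is additive under disjoint union, and it vanishes if $\chi$ is trivial.

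\begin{theorem}[{\cite[Lemma 3.1]{CG}}]\label{thm:surgery}
Let $K$ be a knot and $f\in\Z$. If a character $\chi$ of $H_1(S^3_f(K))$ sends the meridian to $e^{2\pi is}$, with $0<s<1$, then
\[
\sigma(S^3_f(K),\chi)=\sigma_K(e^{2\pi is})-\sgn f+2fs(1-s).
\]
\end{theorem}

Given a framed curve $\eta\subset Y$ and a knot $J$, the \emph{infection} $Y(\eta,J)$ is obtained by replacing a tubular neighbourhood of $\eta$ with the exterior of $J$. The meridian and the longitude of $J$ are glued to the longitude and the meridian of $\eta$, respectively. There is a natural identification $H_1(Y(\eta,J))=H_1(Y)$. The next formula is well known (cf.\ \cite{Lit}); we recall the proof.

\begin{lemma}\label{lem:infection}
For every character $\chi$ we have $\sigma(Y(\eta,J),\chi)=\sigma(Y,\chi)+\sigma_J(\chi(\eta))$.
\end{lemma}

\begin{proof}
Choose $Z$ with $\del Z=S^3_0(J)$ such that the isomorphism $H_1(\del Z)\to\Z$ extends to $H_1(Z)$. Glue $Z$ to $Y\times[0,1]$ by identifying the surgery solid torus with a neighbourhood of $\eta\times\{1\}$. This gives a cobordism $E$ from $Y$ to $Y(\eta,J)$, and $\chi$ extends to $E$ so that it factors through $\Z$ on $Z$. With either twisted or untwisted coefficients, the first homology of the solid torus injects into that of $Z$, so $H_2(E)=H_2(Y)\oplus H_2(Z)$. Thus
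\[
\sigma_\chi(E)-\sigma(E)=\sigma_\chi(Z)-\sigma(Z)=\sigma_J(\chi(\eta)),
\]
by Theorem \ref{thm:surgery} if $\chi(\eta)\neq1$, and trivially otherwise.
\end{proof}

If $q$ is a prime and $\chi^q=1$, we write
\[
\rho(Y,\chi):=\frac1q\sum_{j=0}^{q-1}\sigma(Y,\chi^j).
\]
Up to sign, this is the Cheeger-Gromov $L^2$ $\rho$-invariant of the associated $\Z/q$-cover. The following is therefore a special case of a theorem of Cha.

\begin{theorem}[{\cite[Theorem 1.5]{Cha16}}]\label{thm:Cha}
If $Y$ has a triangulation with $n$ tetrahedra, then $|\rho(Y,\chi)|\leq 363090\,n$ for every prime $q$ and every $\chi$ with $\chi^q=1$.
\end{theorem}

\subsection{Arf invariant}
We need the relative form of Rokhlin's theorem only for discs. Here $\ks$ is the Kirby-Siebenmann invariant.

\begin{theorem}[{see \cite[Theorem 3.1]{MMP}}]\label{thm:Arf}
Let $X$ be a closed, connected 4-manifold with $H_1(X)=0$. If a knot $K$ bounds a disc in $X^\circ$ whose class $w$ is characteristic, then
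\[
\frac{\sigma(X)-w^2}{8}\equiv\Arf K+\ks(X)\pmod2.
\]
\end{theorem}

\subsection{Disc exteriors for split links}\label{sec:exterior}
Let $X$ be closed and connected, and suppose that the split union of knots $L_1,\dots,L_c$ bounds disjoint discs $D_i\subset X^\circ$, with classes $\alpha_i$. Choose disjoint 3-balls in $S^3$ containing the $L_i$, and thicken them to disjoint 4-balls inside the deleted $B^4$. Let $X'$ be the complement in $X$ of the interiors of these $c$ balls. Then $D_i$ is properly embedded in $X'$, and its boundary is the knot $L_i$ in the $i$-th boundary sphere.

Let $W$ be the exterior of the discs in $X'$. Its boundary is the disjoint union of the manifolds $S^3_{-\alpha_i^2}(L_i)$, and $X$ is the union of $W$ and $c$ knot traces with framings $\alpha_i^2$. For $R=\Z$ or $\F_p$, the sequence of the pair $(X',W)$ gives an exact sequence
\begin{equation}\label{eq:sequence}
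0\to H_2(W;R)\to H_2(X;R)\to R^c\to H_1(W;R)\to H_1(X;R)\to0.
\end{equation}
Here $x\in H_2(X;R)$ maps to $(x\cdot\alpha_i)_i$, and the basis vectors of $R^c$ map to the meridians of the discs.

Suppose that $\psi$ is a non-trivial character of $H_1(W)$ whose order is a power of a prime $p$, and let $\zeta$ generate its image. The twisted chain complex of a finite CW model of $W$ is defined over $\Z[\zeta]$, and modulo $1-\zeta$ it becomes the untwisted complex over $\F_p$. The ranks of the differentials can only drop under this reduction, so
\begin{equation}\label{eq:betti}
\dim H_2(W;\CC_\psi)\leq\dim H_2(W;\F_p)\leq\dim H_2(X;\F_p).
\end{equation}

\section{Slice links in simply connected 4-manifolds}

In this section we prove the lower bound in Theorem \ref{thm:main}. The first step is a variation on Freedman's construction of a manifold with prescribed intersection form; for knots, compare \cite[Corollary 1.15]{KPRT} and \cite[Corollary 1.3]{COP}.

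\begin{proposition}\label{prop:realise}
Let $X$ be a closed, simply connected 4-manifold, and let $L=L_1\cup\dots\cup L_n$ be a link. Suppose that $\alpha_1,\dots,\alpha_n$ form a basis of a direct summand $S\subset H_2(X)$, and that $\alpha_i\cdot\alpha_j=-\lk(L_i,L_j)$ for $i\neq j$. If $Q_X$ is odd, suppose also that $S$ contains no characteristic class. Then $L$ is topologically slice in $X$.
\end{proposition}

\begin{proof}
Complete the $\alpha_i$ to a basis $\alpha_1,\dots,\alpha_b$ of $H_2(X)$. Add components $L_{n+1},\dots,L_b$ to $L$ so that $\alpha_i\cdot\alpha_j=-\lk(L_i,L_j)$ for all $i\neq j$. Attach 2-handles to $B^4$ along the mirror of this link, with framings $\alpha_i^2$. The result has intersection form $Q_X$, so its boundary is a homology sphere, which bounds a contractible manifold by \cite{Fre}. Capping off gives a closed, simply connected manifold $X_1$ with form $Q_X$. The cores of the handles are slice discs in $X_1$ for the enlarged link, with classes $\alpha_i$.

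If $Q_X$ is even, then $X_1\cong X$ by Freedman's classification \cite{Fre, FQ}. If $Q_X$ is odd, the same conclusion holds provided that $\ks(X_1)=\ks(X)$. To arrange this, let $I$ be the set of indices for which $w=\sum_{i\in I}\alpha_i$ is characteristic. By hypothesis $I$ contains some $j>n$. A band sum $K$ of the components $L_i$ with $i\in I$ bounds a disc in $X_1^\circ$ with class $w$. Tying a local trefoil into $L_j$ changes $\Arf K$, but it changes neither $L$ nor the linking numbers. By Theorem \ref{thm:Arf} it changes $\ks(X_1)$, so one of the two choices for $L_j$ gives $X_1\cong X$.
\end{proof}

It remains to find the classes $\alpha_i$. Note that their squares are not prescribed.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a unimodular lattice of rank $b$. Set $n=b/2$ if $\Lambda$ is even, and $n=b-1$ if $\Lambda$ is odd. For any integers $l_{ij}$, $1\leq i<j\leq n$, there is a basis $\alpha_1,\dots,\alpha_n$ of a direct summand $S\subset\Lambda$ with $\alpha_i\cdot\alpha_j=l_{ij}$ for $i<j$. If $\Lambda$ is odd, $S$ can be chosen to contain no characteristic vector.
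\end{lemma}

\begin{proof}
We choose the vectors one at a time. Suppose that $\alpha_1,\dots,\alpha_k$ have been chosen, with $0\leq k<n$, and that they form a basis of a summand $S$. Put $M=S^\perp$ and $F=\Lambda/S$, and denote images in $\Lambda/p\Lambda$ by a subscript $p$. Since $\Lambda\to\Hom(S,\Z)$ is onto, the set
\[
C=\{v\in\Lambda : v\cdot\alpha_i=l_{i,k+1}\text{ for all }i\leq k\}
\]
is a coset of $M$. Moreover $M$ is a summand of rank $b-k$, so $M_p$ is the orthogonal complement of $S_p$ for every prime $p$. We must find $\alpha_{k+1}\in C$ whose image in $F$ is primitive.

\underline{Case 1: $\Lambda$ is even.}
As $b-k>k$, we have $M_p\not\subset S_p$ for every $p$. So the image of $M$ in $F$ is not contained in $pF$ for any $p$. By the Smith normal form, this image contains the first vector of some basis of $F$. Hence some element of $C$ has first coordinate $1$ in $F$, and we take it as $\alpha_{k+1}$.

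\underline{Case 2: $\Lambda$ is odd.}
We carry three more conditions through the induction, all of which hold for $k=0$:
\begin{itemize}
\item[(a)] the Gram determinant $d$ of $S$ is odd;
\item[(b)] $S^\perp$ contains a vector of odd square;
\item[(c)] for every prime $p$, the radical of $S_p$ has dimension at most $1$.
\end{itemize}
Condition (b) implies that $S$ contains no characteristic vector. Observe that $M$ and $F$ have rank $b-k\geq2$. We first choose $v_p\in C_p\setminus S_p$ for each prime $p\mid 2d$.

For $p=2$, conditions (a) and (b) say that $\Lambda_2=S_2\oplus M_2$, and that the form on $M_2$ is non-degenerate and not alternating. So $M_2$ has an orthonormal basis $e_1,\dots,e_{b-k}$. Choose $v_2\in C_2\cap(e_1+S_2)$. Then $S_2+\langle v_2\rangle$ is non-degenerate and orthogonal to $e_2$.

For $p\mid d$, the common radical $S_p\cap M_p$ of $S_p$ and $M_p$ is a line $\langle z\rangle$. The product $v\cdot z$ is the same for all $v\in C_p$. If it is non-zero, choose any $v_p\in C_p$; then $S_p+\langle v_p\rangle$ is non-degenerate. If it is zero, then $C_p\subset z^\perp=S_p+M_p$. Since $p$ is odd and the form on $M_p$ is non-zero, there is $y\in M_p$ with $y^2\neq0$. Choose $v_p\in C_p\cap(y+S_p)$. Then $S_p+\langle v_p\rangle=S_p\oplus\langle y\rangle$ has radical $\langle z\rangle$.

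By the Chinese remainder theorem, some $v\in C$ reduces to $v_p$ for all $p\mid2d$. Its image $\bar v\in F\cong\Z^{b-k}$ is non-zero modulo each of these primes. We can make $\bar v$ primitive by adding an element of $2d^2F$: first make its second coordinate non-zero, and then make its first coordinate non-zero modulo every prime that divides the second coordinate but not $2d$. Since $S\oplus M$ has index $|d|$ in $\Lambda$, the subgroup $2d^2F$ lies in the image of $2dM$. So there is $\alpha_{k+1}\in v+2dM\subset C$ with primitive image in $F$.

By the choice of the $v_p$, the summand $S+\Z\alpha_{k+1}$ satisfies (a) and (b), and it satisfies (c) for $p\mid2d$. For the other primes (c) holds because $S_p$ is a non-degenerate subspace of codimension $1$.
\end{proof}

\begin{remark}\label{rem:MM}
The link $A\cup B$ of \cite[Theorem 1.1]{MM24} has $\lk(A,B)=-29$ and $\Arf A=1$. Attach 2-handles along its mirror with framings $24$ and $35$, one of the pairs singled out in \cite[Remark 6.3]{MM24}. The form is odd, with determinant $-1$, and the class of the first handle is characteristic. After capping off with a contractible manifold, Theorem \ref{thm:Arf} gives $\ks\equiv 3+1\equiv0$. The closed manifold is therefore homeomorphic to $\CP\#\bCP$, and the link is topologically slice in it.
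\end{remark}

\section{A 2-component link not topologically slice in \texorpdfstring{$\CP\#\bCP$}{a blown-up CP2}}

Theorem \ref{thm:example} needs only the Levine-Tristram signatures and the Arf invariant. In this section $X=\CP\#\bCP$, and we identify $H_2(X)$ with $\Z^2$ so that $(x,y)^2=x^2-y^2$. We use a two-component form of the inequality of Viro and Gilmer \cite{Vir, Gil81}.

\begin{lemma}\label{lem:two}
Suppose that a split link $A\sqcup B$ bounds disjoint discs in $X^\circ$, with classes $\alpha$ and $\beta$. Let $p$ be a prime, and let $s,t\in[0,1)\cap\Z[1/p]$ be such that $s\alpha+t\beta$ is an integral class. Then
\[
\left|\sigma_A(e^{2\pi is})+\sigma_B(e^{2\pi it})-2\alpha^2s(1-s)-2\beta^2t(1-t)\right|\leq2.
\]
\end{lemma}

\begin{proof}
Suppose that $s,t\neq0$, and let $W$ be as in Section \ref{sec:exterior}. By \eqref{eq:sequence}, there is a character $\psi$ of $H_1(W)$, of order a power of $p$, sending the meridians to $e^{2\pi is}$ and $e^{2\pi it}$. Novikov additivity gives $\sigma(W)=-\sgn\alpha^2-\sgn\beta^2$. By Theorem \ref{thm:surgery}, the expression inside the absolute value is $\sigma(W)+\sigma(\del W,\psi)=\sigma_\psi(W)$, and we conclude by \eqref{eq:betti}. If exactly one of $s$ and $t$ vanishes, we discard the corresponding disc and argue in the same way. If both vanish there is nothing to prove.
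\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Suppose that the link is slice. The classes of the two discs are orthogonal, so they cannot both have positive square. Name the components $A=\#^kT_{2,-3}$ and $B=\#^lT_{2,-3}$, where $\{k,l\}=\{6,7\}$, so that the class $\beta$ of the second disc has $\beta^2\leq0$. For $(s,t)$ as in Lemma \ref{lem:two}, we have
\begin{equation}\label{eq:trefoils}
\left|k\,u(s)+l\,u(t)-\alpha^2s(1-s)-\beta^2t(1-t)\right|\leq1.
\end{equation}
For a prime $p$, put $s_p=\lfloor p/2\rfloor/p$. Then $u(s_p)=1$ and $\frac29\leq s_p(1-s_p)\leq\frac14$.

If $\beta$ were divisible by $p$, the pair $(0,s_p)$ would violate \eqref{eq:trefoils}. So $\beta=(y,x)$ with $x$ and $y$ coprime, and $\alpha=a(x,y)$ for some integer $a$. After reversing $A$ if necessary, $a\geq0$. With $d=x^2-y^2\geq0$, we have $\alpha^2=a^2d$ and $\beta^2=-d$. If $a\neq1$, then $a$ has a prime divisor $p$, and the pair $(s_p,0)$ gives $4(k-1)\leq a^2d\leq\frac92(k+1)$. Thus
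\begin{equation}\label{eq:range}
a=1\qquad\text{or}\qquad 20\leq a^2d\leq36.
\end{equation}

\underline{Case 1: $d=0$.}
Then $a=1$ and $\alpha=\pm\beta$. The pair $(\frac12,\frac12)$ violates \eqref{eq:trefoils}.

\underline{Case 2: $d=1$.}
Then $a\in\{1,5,6\}$. For $a=5$ the pair $(\frac15,0)$ gives $|k-4|\leq1$, and for $a=6$ the pair $(\frac12,0)$ gives $|k-9|\leq1$. Both are false. For $a=1$, the class $\alpha+\beta$ is characteristic with square $0$, and it is represented by a disc with boundary $A\#B=\#^{13}T_{2,-3}$. This knot has Arf invariant $1$, contradicting Theorem \ref{thm:Arf}.

\underline{Case 3: $d>1$.}
Here $a\geq1$ by \eqref{eq:range}. Since $d\not\equiv2\pmod4$, there is a prime $p$ such that the $p$-part of $d$ exceeds $2$. Every $v\in H_2(X)$ can be written as
\[
v=\frac{v\cdot(x,y)}{ad}\,\alpha-\frac{v\cdot(y,x)}{d}\,\beta,
\]
and each numerator takes all integer values as $v$ varies. So the finite group of pairs $(s,t)\in(\Q/\Z)^2$ with $s\alpha+t\beta$ integral projects onto cyclic groups of orders $ad$ and $d$. Let $P$ be its $p$-primary part. By \eqref{eq:half}, each of $u(s)$ and $u(t)$ equals $1$ on more than half of $P$.

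If $a=1$, the two projections of $P$ have the same image, so the last two terms of \eqref{eq:trefoils} cancel on average over $P$. The first two terms have average greater than $13/2$, a contradiction. If $a>1$, choose $(s,t)\in P$ with $u(s)=u(t)=1$. Then \eqref{eq:trefoils} and \eqref{eq:range} give $13\leq1+a^2d/4\leq10$, again a contradiction.
\end{proof}

\section{A Casson-Gordon bound for arbitrary fillings}

The aim of this section is the following estimate. Its point is that the right-hand side involves only the part of $H_1(V)$ that comes from the boundary.

\begin{theorem}\label{thm:bound}
Let $V$ be a connected 4-manifold whose boundary is a non-empty disjoint union of rational homology spheres. Suppose that the image $B$ of $H_1(\del V)\to H_1(V)$ is generated by $m$ elements. Let $\chi$ be a non-trivial character of $B$ of prime power order, viewed as a character of $H_1(\del V)$. Then
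\[
|\sigma(\del V,\chi)|\leq2b_2(V)+2m-1.
\]
\end{theorem}

\subsection{Extending characters}
A given extension of $\chi$ to $H_1(V)$ may have large twisted homology. The next lemma shows that some extension does not. The description of the maximal minors in the second paragraph of its proof is borrowed from the classical proof of the principal ideal theorem (see \cite[Section VI.7]{Neu}).

\begin{lemma}\label{lem:extension}
Let $G$ be a finitely presented group with finite abelianisation $H$, and let $B\subset H$ be a subgroup generated by $m$ elements. Let $\chi$ be a non-trivial character of $B$ whose order is a power of a prime $q$. Then $\chi$ extends to a character $\psi$ of $H$ with $\dim H_1(G;\CC_\psi)\leq m-1$.
\end{lemma}

\begin{proof}
Take a finite presentation of $G$ with generators $x_1,\dots,x_k$, where $k>m$. Let $A$ be its matrix of Fox derivatives over $\Z[H]$, with one row for each relator. Adding $m$ relators that represent generators of $B$, we get a group with abelianisation $\bar H=H/B$. Its Fox matrix $\bar A$ over $\Z[\bar H]$ consists of the image of $A$ and $m$ further rows. We write $\varepsilon$ for the augmentation of a group ring.

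The fundamental formula of Fox calculus says that $\bar A$ annihilates the column vector $(x_i-1)_i$. Multiplying by adjugates, we see that every $k\times k$ minor $\Delta$ of $\bar A$ satisfies $\Delta\cdot(x_i-1)=0$ for all $i$. Hence
\[
\Delta=c_\Delta\sum_{h\in\bar H}h\qquad\text{for some }c_\Delta\in\Z.
\]
The integer matrix $\varepsilon(\bar A)$ presents $\bar H$, so its $k\times k$ minors $c_\Delta|\bar H|$ have greatest common divisor $|\bar H|$. Therefore some $c_\Delta$ is prime to $q$, and the corresponding $\Delta$ is non-zero in $\F_q[\bar H]$.

At least $k-m$ rows of this minor come from $A$. By Laplace expansion along $k-m$ such rows, some $(k-m)\times(k-m)$ minor $\delta\in\Z[H]$ of $A$ has non-zero image in $\F_q[\bar H]$. Write $\delta=\sum_h\delta_hh$, where $h$ runs over coset representatives for $B$ in $H$ and $\delta_h\in\Z[B]$. Then $\varepsilon(\delta_h)\not\equiv0\pmod q$ for some $h$, which we fix. If $\zeta$ generates the image of $\chi$, then $\chi(\delta_h)$ reduces to $\varepsilon(\delta_h)$ in $\Z[\zeta]/(1-\zeta)=\F_q$. So $\chi(\delta_h)\neq0$.

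Now sum over all extensions $\psi$ of $\chi$ to $H$. These differ from one another by the characters of $\bar H$, so orthogonality of characters gives
\[
\sum_\psi\psi(\delta h^{-1})=|\bar H|\,\chi(\delta_h)\neq0.
\]
Thus $\psi(\delta)\neq0$ for some extension $\psi$. In the $\psi$-twisted chain complex of the presentation 2-complex, the 1-chains have dimension $k$, the differential $\del_2=\psi(A)$ has rank at least $k-m$, and $\del_1$ has rank $1$ because $\psi$ is non-trivial. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $c$ be the number of components of $\del V$. By duality, $b_3(V)=b_1(V)+c-1$. Perform surgery on interior circles that represent a basis of $H_1(V)/\Tors$. Each surgery raises the Euler characteristic by $2$ and lowers $b_1$ and $b_3$ by $1$, so it preserves $b_2$. The finite group $B$ is also unchanged. We may therefore assume that $H_1(V)$ is finite. The Euler characteristic of $V$ is then $b_2(V)+2-c$.

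Let $\psi$ be the extension of $\chi$ given by Lemma \ref{lem:extension} for $G=\pi_1(V)$, and write $b_i^\psi=\dim H_i(V;\CC_\psi)$. We have $b_0^\psi=b_4^\psi=0$ and $b_1^\psi\leq m-1$. Since $\psi$ is non-trivial on at least one boundary component, duality and the sequence of the pair give
\[
b_3^\psi=\dim H_1(V,\del V;\CC_\psi)\leq b_1^\psi+\dim H_0(\del V;\CC_\psi)\leq m+c-2.
\]
Computing the Euler characteristic with twisted coefficients, we obtain
\[
b_2^\psi\leq(b_2(V)+2-c)+(m-1)+(m+c-2)=b_2(V)+2m-1.
\]
Finally, $|\sigma(\del V,\chi)|=|\sigma_\psi(V)-\sigma(V)|\leq b_2^\psi+b_2(V)$.
\end{proof}

\subsection{Finding characters}
To apply Theorem \ref{thm:bound} we need $B$ to be non-trivial. This will follow from a standard duality argument.

\begin{lemma}\label{lem:survive}
Let $V$ and $B$ be as in Theorem \ref{thm:bound}, and let $q$ be a prime that does not divide $|B|$. Then the boundary map induces a surjection
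\[
\bigl(H_2(V,\del V)/\Tors\bigr)\otimes\F_q\longrightarrow H_1(\del V;\F_q).
\]
\end{lemma}

\begin{proof}
We use coefficients in the localisation $\Z_{(q)}$. By hypothesis the sequence of the pair breaks into the exact sequences
\begin{gather*}
0\to H_2(V)\to H_2(V,\del V)\to H_1(\del V)\to0,\\
0\to H_1(V)\to H_1(V,\del V)\to H_0(\del V).
\end{gather*}
The second sequence, together with duality and universal coefficients, gives
\[
\Tors H_2(V,\del V)\cong\Tors H_1(V)\cong\Tors H_1(V,\del V)\cong\Tors H_2(V).
\]
These groups are finite, so the injection in the first sequence is bijective on torsion. Hence the surjection $H_2(V,\del V)\to H_1(\del V)$ kills the torsion subgroup.
\end{proof}

\section{Links not topologically slice in a given 4-manifold}

We now prove Theorem \ref{thm:independent} and deduce Theorem \ref{thm:main}. Fix $N\geq0$.

\subsection{The structure of the knots \texorpdfstring{$K_0$ and $K_1$}{K0 and K1}}
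Let $R_0$ be the connected sum of $N+1$ copies of the stevedore knot $6_1$, and let $R_1=R_0\#T_{2,3}$. Choose $\tau$ so that each $R_i$ is a full subcomplex of a triangulation of $S^3$ with at most $\tau$ tetrahedra. This triangulation lifts to a triangulation of the $p$-fold cyclic branched cover $\Sigma_p(R_i)$ with at most $p\tau$ tetrahedra. Put
\begin{equation}\label{eq:r}
J=\#^rT_{2,3},\qquad\text{where }r>363090(N+1)\tau+2N+4(N+1)(N+2).
\end{equation}
The idea of choosing a knot whose signatures outweigh a Cheeger-Gromov bound is due to Cochran-Teichner \cite{CT}.

Present a Seifert surface for $R_i$, of genus at most $N+2$, as a disc with bands. Let $\eta_1,\eta_2,\dots$ be small 0-framed circles around the bands. We define $K_i$ by tying $J$ into every band without changing its framing, that is, by infection along all the $\eta_j$. Then $K_i$ and $R_i$ have the same Seifert form, so $\Arf K_i=i$. For every prime $p$, the cover $\Sigma_p(K_i)$ is a rational homology sphere with the following properties.

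\begin{itemize}
\item[\textbf{(P1)}] It is obtained from $\Sigma_p(R_i)$ by infection with $J$ along all the lifts of the $\eta_j$. There are at most $2(N+2)p$ lifts, their classes generate $H_1(\Sigma_p(K_i))$, and the deck group permutes the $p$ lifts of each $\eta_j$ transitively.
\item[\textbf{(P2)}] If $q$ is a prime factor of $2^p-1$, then each generator of the deck group has an eigenspace of dimension at least $N+1$ in $H_1(\Sigma_p(K_i);\F_q)$.
\end{itemize}

Property (P1) follows from the usual construction of the cover by cutting along the Seifert surface. For (P2), recall that $H_1(\Sigma_p(K_i))$ is the quotient of the Alexander module by $t^p-1$, and that the Alexander module of $6_1$ is $\Z[t^{\pm1}]/\bigl((t-2)(2t-1)\bigr)$. Since $2^p=1$ in $\F_q$, the module $H_1(\Sigma_p(K_i);\F_q)$ surjects onto $\bigl(\F_q[t]/(t-2)\bigr)^{N+1}$. So $t$ has an eigenspace of the required dimension, and hence so do its powers.

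\subsection{Ruling out small equivariant fillings}

\begin{proposition}\label{prop:filling}
Let $p$ be a prime. There is no connected 4-manifold $V$ with an action of $\Z/p$ such that:
\begin{enumerate}
\item $\del V$ has between $1$ and $N+1$ components, each of which is a copy of $\Sigma_p(K_0)$ or $\Sigma_p(K_1)$ on which $\Z/p$ acts as the deck group;
\item every eigenspace of a generator of $\Z/p$ on $H_2(V;\CC)$ has dimension at most $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $V$ exists. Let $B$ be the image of $H_1(\del V)$ in $H_1(V)$, and let $q$ be a prime factor of $2^p-1$. Then $q$ is odd and $2$ has order $p$ modulo $q$, so $t^p-1$ has $p$ distinct roots in $\F_q$.

We first find a character. The lattice $H_2(V,\del V)/\Tors$ has complexification $H_2(V;\CC)$. By (2), the characteristic polynomial of the generator on this lattice is
\[
(t-1)^a(1+t+\dots+t^{p-1})^b,\qquad a,b\leq N.
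\]
Modulo $q$, all its roots have multiplicity at most $N$. By (P2), the reduction of the lattice cannot surject equivariantly onto $H_1(\del V;\F_q)$. Lemma \ref{lem:survive} then shows that $\Hom(B,\F_q)\neq0$. Choose an eigenvector $\phi\in\Hom(B,\F_q)$ for the action of $\Z/p$, and let $\chi=e^{2\pi i\phi/q}$. By (P1), $\phi$ is non-zero on some lift of some $\eta_j$. Being an eigenvector, it is non-zero on all $p$ lifts in the same orbit.

Next we bound $\rho(\del V,\chi)$ using $V$. We have $b_2(V)\leq Np$, and $B$ is generated by $2(N+1)(N+2)p$ elements. Applying Theorem \ref{thm:bound} to the non-trivial powers of $\chi$ and averaging, we get
\begin{equation}\label{eq:upper}
|\rho(\del V,\chi)|\leq\bigl(2N+4(N+1)(N+2)\bigr)p.
\end{equation}

Lastly we estimate the same number directly. Let $Y$ be the union of copies of $\Sigma_p(R_0)$ and $\Sigma_p(R_1)$ from which $\del V$ is obtained by infection. By Lemma \ref{lem:infection},
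\[
\rho(\del V,\chi)=\rho(Y,\chi)+\sum_{\tilde\eta}\frac1q\sum_{k=0}^{q-1}\sigma_J\bigl(\chi(\tilde\eta)^k\bigr),
\]
where $\tilde\eta$ runs over all the lifts. A lift with $\chi(\tilde\eta)=1$ contributes $0$. A lift with $\chi(\tilde\eta)\neq1$ contributes less than $-r$, by \eqref{eq:half}, and there are at least $p$ of these. Theorem \ref{thm:Cha} now gives
\[
\rho(\del V,\chi)\leq\bigl(363090(N+1)\tau-r\bigr)p.
\]
By \eqref{eq:r}, this contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:independent}}
Suppose that the classes of the discs are dependent in $H_2(X;\F_p)$. Keep only the components in a minimal dependent set. We then have a relation
\[
a_1\alpha_1+\dots+a_c\alpha_c=0,\qquad a_i\in\F_p\setminus\{0\},\quad1\leq c\leq N+1.
\]
Let $X'$ and $W$ be as in Section \ref{sec:exterior}. The functional $(a_1,\dots,a_c)$ on $\F_p^c$ vanishes on the image of $H_2(X;\F_p)$ in \eqref{eq:sequence}. It therefore descends to the span of the meridians in $H_1(W;\F_p)$, and we extend it linearly to all of $H_1(W;\F_p)$.

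This defines a connected $p$-fold cyclic cover $\widetilde W\to W$ which is non-trivial on each meridian. Gluing in $c$ copies of $D^2\times D^2$, we obtain a cover $V\to X'$ branched along the discs. It satisfies condition (1) of Proposition \ref{prop:filling}.

By transfer, the invariant part of $H_2(V;\CC)$ is $H_2(X';\CC)$, which has dimension $b_2(X)\leq N$. The deck group acts trivially on $H_*(V,\widetilde W;\CC)$. So every other eigenspace of $H_2(V;\CC)$ is isomorphic to the corresponding eigenspace of $H_2(\widetilde W;\CC)$, namely $H_2(W;\CC_\psi)$ for a character $\psi$ of order $p$. By \eqref{eq:betti} its dimension is at most $N$. Thus $V$ also satisfies condition (2), contradicting Proposition \ref{prop:filling}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $b=b_2(X)$. By Proposition \ref{prop:realise} and Lemma \ref{lem:lattice}, every link with $b-1$ components is topologically slice in $X$ if $Q_X$ is odd, and every link with $b/2$ components is if $Q_X$ is even. Links with fewer components are sublinks of these, so they are slice as well.

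For the upper bound, take the knots $K_0$ and $K_1$ of Theorem \ref{thm:independent} with $N=b$. Note that $H_2(X;\F_p)=H_2(X)\otimes\F_p$ has dimension $b$ for every $p$.

Suppose that $Q_X$ is even, and let $L$ be the split union of $b/2+1$ copies of $K_0$. The classes of a set of slice discs for $L$ would be pairwise orthogonal and have even squares. They would thus span a totally isotropic subspace of $H_2(X;\F_2)$, which has dimension at most $b/2$. This contradicts Theorem \ref{thm:independent}.

Suppose that $Q_X$ is odd. Let $L$ be the split union of $b-1$ copies of $K_0$ and one copy of $K_j$, where $j\not\equiv\ks(X)\pmod2$. By Theorem \ref{thm:independent}, the classes $\alpha_1,\dots,\alpha_b$ of a set of slice discs for $L$ would be independent modulo every prime, so they would form a basis of $H_2(X)$. This basis is orthogonal, so $\alpha_i^2=\pm1$, and $w=\alpha_1+\dots+\alpha_b$ is characteristic with $w^2=\sigma(X)$. The connected sum of the components of $L$ has Arf invariant $j$ and bounds a disc with class $w$. Theorem \ref{thm:Arf} gives $j\equiv\ks(X)$, a contradiction. \qed

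\begin{remark}
The proof of the upper bound used only $H_1(X)=0$. For an arbitrary closed, connected, oriented $X$, we can apply Theorem \ref{thm:independent} with a prime that does not divide the order of $\Tors H_*(X)$. This gives $s(X)\leq b_2(X)+1$.
\end{remark}

\section{Non-orientable surfaces and rational homology balls}

We end with the two applications announced in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:nonorientable}]
Let $K_0$ be the knot constructed for the given $N$, and suppose that it bounds $F\subset B^4$ with $b_1(F)\leq N$. Let $W$ be the exterior of $F$. By the Thom isomorphism, $H_1(W;\F_2)\cong\F_2$ is generated by the meridian, and $H_2(W;\F_2)\cong H_1(F;\F_2)$ has dimension at most $N$. Let $\psi$ be the character of $H_1(W)$ of order $2$, and let $V$ be the corresponding double cover of $B^4$ branched along $F$, so that $\del V=\Sigma_2(K_0)$.

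The invariant part of $H_2(V;\CC)$ is $H_2(B^4;\CC)=0$. The deck transformation acts on the normal bundle of the branch set by $-1$, which preserves the orientation of each fibre, so it acts trivially on the homology of the disc bundle relative to the circle bundle. Hence the anti-invariant part of $H_2(V;\CC)$ is $H_2(W;\CC_\psi)$. The first inequality in \eqref{eq:betti} holds for this $W$ too, so the dimension is at most $N$. This contradicts Proposition \ref{prop:filling} with $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Witt}]
The subgroup of order $2$ in $H_1(S^3_4(K))=\Z/4$ is a metaboliser for the linking form. Suppose that $S^3_4(K)$ bounds a rational homology ball $V$. The image $B$ of $H_1(\del V)$ in $H_1(V)$ is cyclic, and its order is even by Lemma \ref{lem:survive}. So the character $\chi$ of $H_1(\del V)$ of order $2$ factors through $B$. Theorem \ref{thm:surgery}, and Theorem \ref{thm:bound} with $m=1$, give
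\[
|\sigma_K(-1)+1|=|\sigma(S^3_4(K),\chi)|\leq1.
\]
As $\sigma_K(-1)$ is even, it must be $0$ or $-2$.
\end{proof}

\end{document}
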